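\documentclass[12pt]{amsart}
\usepackage{times,fullpage}
\usepackage{latexsym,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\id}{id}

\title{Pontryagin numbers, volume and polynomial finiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{primary 53C23, 57R20; secondary 53C21, 55S45, 57R65}

\begin{document}

\begin{abstract}
We prove that the number of diffeomorphism types of simply connected closed manifolds of dimension $n\geq 5$ with sectional curvature $\geq -1$, diameter $\leq D$ and volume $\geq v$ grows at most polynomially in $1/v$. For arbitrary fundamental groups we obtain polynomial bounds on Pontryagin numbers and on torsion in homology. Polynomial growth occurs already in nonnegative curvature.
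\end{abstract}

\maketitle

\section{Introduction}

How quickly can topology become complicated when a manifold collapses under a lower curvature bound? Let $\M(n,D,v)$ be the class of connected closed Riemannian $n$-manifolds with sectional curvature $\geq -1$, diameter $\leq D$ and volume $\geq v$, where $0<v\leq 1/2$. Grove, Petersen and Wu~\cite{GP,GPW} proved that this class contains finitely many homotopy types and, for $n\geq 5$, finitely many diffeomorphism types. As $v\to 0$ the Betti numbers stay bounded, by Gromov's theorem~\cite{G1}. Kotschick~\cite{K} showed that, among linear combinations of Pontryagin numbers, only the multiples of the signature share this property. Our main result says that the number of manifolds nevertheless grows slowly:

\begin{thm}\label{t:main}
For every $n\geq 5$ and $D>0$ there is an $N$ such that, for all $v$, the simply connected manifolds in $\M(n,D,v)$ fall into at most $v^{-N}$ diffeomorphism types.
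\end{thm}

The proof rests on estimates that need no assumption on the fundamental group:

\begin{thm}\label{t:inv}
For every $n$ and $D$ there is an $N$ such that all $M\in\M(n,D,v)$ satisfy $|\Tors H_*(M;\Z)|\leq v^{-N}$. If $M$ is oriented, then $H^*(M;\Z)/\Tors$ has a homogeneous basis in which the structure constants of the cup product and the coordinates of the Pontryagin classes have absolute value at most $v^{-N}$. The same bound holds for all Pontryagin numbers.
\end{thm}

This leads to a quantitative form of Kotschick's theorem:

\begin{cor}\label{c}
Let $f$ be a rational linear combination of Pontryagin numbers in dimension $4m$ which is not proportional to the signature. Let $f(v)$ be the maximum of $|f|$ over connected closed oriented manifolds of nonnegative sectional curvature, diameter $\leq 1$ and volume $\geq v$. There are $c,N>0$ such that $c/v\leq f(v)\leq v^{-N}$ for all small $v$.
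\end{cor}

The examples behind this corollary also give at least $c/v$ diffeomorphism types in each dimension $4m\geq 8$. Thus polynomial growth is the correct order in both theorems. We do not determine the optimal exponents, and those given by our proofs are very large. We also leave open whether Theorem~\ref{t:main} holds without simple connectivity.

The covering arguments used for finiteness theorems since Cheeger's~\cite{Ch} describe $M$ by a complex whose number of simplices is a power of $1/v$. Counting such complexes, or estimating the determinants of their boundary maps, gives bounds that are exponential in a power of $1/v$. We know of no better earlier bounds for $\M(n,D,v)$. Under two-sided curvature bounds more is known: by Petrunin and Tuschmann~\cite{PT}, the simply connected manifolds are then quotients of finitely many manifolds by free torus actions. The $2$-connected examples of Grove and Ziller~\cite{GZ} rule out such a description under a lower bound alone.

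To prove the theorems we rework Gromov's induction~\cite{G1}, which Weiss~\cite{W} refined to a domination by a complex with boundedly many cells. We replace its isotopies by gradient flows of semiconcave functions, which are Lipschitz. We stop the induction at a scale polynomial in $v$, using a variant of Perelman's concave functions~\cite{Pe}; compare also~\cite{MY}. The outcome is that $M$ is governed by a bounded number of integers of polynomial size. We extract the Pontryagin classes by making Gromov's proof~\cite{G2} of Novikov's theorem quantitative. We extract the homotopy type using Ekedahl's polynomial cochains~\cite{E}, in the spirit of effective homology~\cite{CK}. Surgery theory finishes the count, as in Sullivan's classification up to finite ambiguity~\cite{S}.

Throughout, $M\in\M(n,D,v)$. A quantity is \emph{bounded} if its absolute value is at most a constant depending only on $n$ and $D$. It is \emph{of polynomial size} if its absolute value is at most $v^{-N}$ with $N$ bounded. After scaling up the metric if necessary, we assume that the diameter of $M$ is at least $1$.

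\section{Deforming metric balls}

We write $u''\leq\lambda$ if this holds, in the sense of distributions, along all unit speed geodesics in the domain of a Lipschitz function $u$. By Hessian comparison, the distance $d_S$ from a closed set satisfies $d_S''\leq 2/d_S$ where $0<d_S\leq 1$.

A function with $u''\leq\lambda$ has a forward gradient flow $y\mapsto y_t$, of speed at most $\Lip u$. As long as the curves and minimal segments concerned stay in the domain,
\begin{equation}\label{eq:flow}
d(y_t,z_t)\leq e^{\lambda t}d(y,z)\ ,\qquad
\frac{d^+}{dt}d(x,y_t)\leq-\frac{u(x)-u(y_t)}{d(x,y_t)}+\frac{\lambda}{2}d(x,y_t)
\end{equation}
for any fixed $x\neq y_t$; see~\cite[Section 2]{Pt}.

Let $0<s\leq R/100$ and $R\leq 1/2$. Call a point $x$ \emph{$(R,s)$-blocked} if there is a point $y$ with $s\leq d(x,y)\leq R/100$ such that
$$
d(y,z)\geq d(x,z)-\tfrac{1}{10}d(x,y)\quad\text{whenever } d(x,z)\geq R \ .
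$$

\begin{lem}\label{l:flow}
There is an $\varepsilon\in(0,1/1000)$, with $1/\varepsilon$ of polynomial size, such that the following holds. If $x$ is not $(R,s)$-blocked, then the closed ball $\bar B(x,R/100)$ can be deformed within itself into $\bar B(x,s)$. If in addition $s\leq\varepsilon R$, it can be contracted within itself to a point. Both homotopies have bounded Lipschitz constants.
\end{lem}
\begin{proof}
Let $w$ be the distance from $M\setminus B(x,R)$. Then $w(x)=R$, and $w''\leq 3/R$ on $B(x,R/20)$. Suppose $s\leq d(x,y)\leq R/100$. There is a $z$ with $d(x,z)\geq R$ and $d(y,z)<d(x,z)-d(x,y)/10$. The point where a segment from $y$ to $z$ leaves $B(x,R)$ shows that
\begin{equation}\label{eq:w}
w(y)<w(x)-\tfrac1{10}d(x,y)\ .
\end{equation}
By~\eqref{eq:flow}, the flow of $w$ decreases the distance from $x$ at rate at least $1/20$ on this shell. Flowing for time $R/5$ gives the first homotopy.

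For the second we construct a strictly concave function. By the Bishop--Gromov inequality, $\vol B(x,R)\geq cvR^n$ with $c=c(n,D)>0$. Let $\xi$ be a unit vector at a point $y\in B(x,R)$. By Bishop's bound on the Jacobian of $\exp_y$, the set of $q\in B(x,R)$ with $|\langle\nabla d_q(y),\xi\rangle|<\delta$ has volume at most $C(n)\delta R^n$. So does $B(x,\delta R)$. Take $\delta=c'v$, with $c'=c'(n,D)<1$ small, and put $A=B(x,R)\setminus B(x,\delta R)$. Then the mean of $\langle\nabla d_q(y),\xi\rangle^2$ over $q\in A$ is at least $\delta^2/2$.

Set $\varepsilon=\delta^3/2000$, $\rho=\varepsilon R$ and $\chi(t)=(t-t^2/8\rho)/40$. On $[-3\rho,3\rho]$ we have $0<\chi'<1/20$ and $\chi''=-1/(160\rho)$. On $B(x,3\rho)$ define
$$
u(y)=w(y)+\frac{1}{\vol A}\int_A\chi\big(d(q,y)-d(q,x)\big)\,dq \ .
$$
Since $d_q''\leq 4/(\delta R)$ on this ball,
$$
u''\leq\frac3R+\frac{1}{5\delta R}-\frac{\delta^2}{320\rho}\leq-\frac1R \ .
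$$
The second summand of $u$ is at most $d(x,y)/40$. If $s\leq\rho$, then~\eqref{eq:w} gives $u(y)<u(x)$ for $\rho\leq d(x,y)<3\rho$. Hence the flow of $u$ preserves $\bar B(x,\rho)$. It contracts distances by $e^{-t/R}$, so its speed is at most $2e^{-t/R}$. The substitution $t=-R\log(1-\tau)$ turns it into a contraction of $\bar B(x,\rho)$, defined for $\tau\in[0,1]$, with bounded Lipschitz constant.
\end{proof}

The next lemma is a form of Gromov's bound on chains of critical points.

\begin{lem}\label{l:chain}
Suppose that $p_i$ is $(R_i,s_i)$-blocked for $i=1,\ldots,k$, and that $d(p_i,p_{i+1})\leq R_{i+1}\leq s_i/100$. Then $k\leq 3^n$.
\end{lem}
\begin{proof}
Let $y_i$ be a point blocking $p_i$, and put $r_i=d(p_i,y_i)$ and $p=p_k$. Then $d(p,p_i)\leq r_i/50$. For $i<j$ we have $r_j\leq 10^{-4}r_i$ and $d(p_j,y_i)\geq R_j$. Writing $a=d(p,y_i)$ and $b=d(p,y_j)$, we find
$$
d(y_j,y_i)\geq d(p_j,y_i)-r_j/10\geq a-b/5 \ .
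$$
Choose segments from $p$ to all the $y_i$. If those to $y_i$ and $y_j$ made an angle of at most $\pi/3$, Hessian comparison would give $d(y_j,y_i)\leq a-b/2+2b^2/a<a-b/5$. So the initial vectors of the segments are unit vectors at mutual distances greater than $1$. There are at most $3^n$ such vectors.
\end{proof}

\begin{lem}\label{l:step}
For every $x$ and every $R\leq 1/2$, the inclusion of $B(x,R/1000)$ in $B(x,R)$ is homotopic, with bounded Lipschitz constant, either to a constant map or to a map into a ball $\bar B(x',s)$ with the following properties: $d(x,x')\leq R/500$, $\varepsilon R<s\leq R/1000$, and every point of $\bar B(x',s)$ is $(R,s/2)$-blocked.
\end{lem}
\begin{proof}
Put $x_0=x$ and $s_i=2^{-i}R/1000$. If all points of $\bar B(x_i,s_i)$ are $(R,s_{i+1})$-blocked, stop and take this ball. Otherwise choose a point $x_{i+1}$ in it which is not. Stop also when $s_{i+1}\leq\varepsilon R$. All the $x_i$ lie within $R/500$ of $x$. Lemma~\ref{l:flow}, applied to the last point chosen, gives the homotopy. If no point was chosen, the constant homotopy will do.
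\end{proof}

We also record a standard approximation by nerves, with its constants.

\begin{lem}\label{l:nerve}
Let $\eta>0$, with $1/\eta$ of polynomial size. There are a simplicial complex $K$ of bounded dimension and maps $\varphi\colon M\to K$ and $\psi\colon K\to M$ with the following properties. The number of simplices and the Lipschitz constants are of polynomial size. The images of simplices under $\psi$ have diameter less than $\eta$, and so do the tracks of some homotopy from $\psi\varphi$ to the identity.
\end{lem}
\begin{proof}
Put $\Lambda=100(100/\varepsilon)^{3^n}$. For $r\leq 1/(2\Lambda)$ let $R_1=\Lambda r$ and $R_{i+1}=\varepsilon R_i/100$. By Lemma~\ref{l:chain}, a point $x$ cannot be $(R_i,\varepsilon R_i)$-blocked for all $i\leq 3^n+1$. So $B(x,r)$ contracts in $B(x,\Lambda r)$ with bounded Lipschitz constant.

Let $K$ be the nerve of the cover by balls of radius $2s$ around a maximal $s$-separated set, and define $\varphi$ by the usual Lipschitz partition of unity. By the Bishop--Gromov inequality, the dimension of $K$ is bounded and its number of simplices is at most a bounded multiple of $s^{-n}$. Construct $\psi$ skeleton by skeleton using the contractions above. Construct the homotopy in the same way over a fine triangulation of $M$. Each step multiplies diameters by at most a bounded multiple of $\Lambda$, so we can take $1/s$ of polynomial size.
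\end{proof}

\section{Chains of polynomial size}

Let $C_*(U)$ be the complex of integral Lipschitz singular chains in $U\subset M$. For $U=M$ it computes the homology of $M$. The \emph{size} of a chain $c=\sum a_\sigma\sigma$ is
$$
|c|=\sum|a_\sigma|(1+\Lip\sigma)\ .
$$
Sizes in direct sums are added. A homomorphism $f$ between such groups, or to $\Z$, is \emph{controlled} if $|f(\sigma)|\leq(|\sigma|/v)^N$ for all simplices $\sigma$, with $N$ depending only on $n$, $D$ and the degree. Sums and compositions of boundedly many controlled maps are controlled. A homotopy with bounded Lipschitz constant induces a controlled chain homotopy.

Fix $d=n+3$. A homomorphism is \emph{thin} if in each degree $\leq d$ it has the form $c\mapsto\sum a_i(c)e_i$, with boundedly many controlled cochains $a_i$ and chains $e_i$ of polynomial size. A chain map is \emph{small} if it is controlled and differs from a thin map by $\partial h+h\partial$ with $h$ controlled. Composing a thin map with a controlled map, on either side, gives a thin map. The same holds for small and controlled chain maps. Constant maps are thin.

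The following is a version of Gromov's covering lemma~\cite{G1}. For a set $J$ of indices we write $U_J=\bigcap_{i\in J}U_i$.

\begin{lem}\label{l:cover}
Let $U_i^0\subset\ldots\subset U_i^{d+1}$ be open sets, with $i$ in a set of bounded cardinality. Assume that all inclusions $U_J^j\to U_J^{j+1}$ are small. Let $A$ be covered by the $U_i^0$ with a Lebesgue number whose inverse is of polynomial size. Then the inclusion $A\to\bigcup U_i^{d+1}$ is small.
\end{lem}
\begin{proof}
A simplex $\sigma$ in $A$ becomes subordinate to the cover after $O(\log(|\sigma|/v))$ barycentric subdivisions, and each subdivision multiplies sizes by a bounded factor. So the usual chain deformation of $C_*(A)$ into the complex of subordinate chains is controlled.

Let $T^j$ be the Mayer--Vietoris complex, with
$$
T^j_m=\bigoplus_{p\geq 0}\ \bigoplus_{|J|=p+1}C_{m-p}(U^j_J)
$$
and differential $\partial+\partial'$, where $\partial'$ lowers $p$. Under $\partial'$, the copies of a fixed simplex $\sigma$ in $T^0$ form the chain complex of the full simplex on $\{i:\sigma\subset U_i^0\}$, augmented onto $\Z\sigma$. Coning from a vertex gives a contraction $\kappa$. Then $\sum_p(-\kappa\partial)^p\kappa$ is a controlled chain map from subordinate chains to $T^0$ which splits the augmentation. It therefore suffices to show that $T^0\to T^{d+1}$ is small.

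Use the direct sum of the given homotopies, with the appropriate signs, to deform $T^j\to T^{j+1}$. The result is a chain map $g_j+\nu_j$, where $g_j$ is thin and $\nu_j$ is controlled and lowers $p$. Expand the composition of these $d+1$ maps. The term $\nu_d\cdots\nu_0$ vanishes in degrees $\leq d$, and every other term has a thin factor.
\end{proof}

\begin{prop}\label{p:small}
The identity of $C_*(M)$ is small.
\end{prop}
\begin{proof}
Call a pair $(x,R)$ good if the inclusion $B(x,R/1000)\to B(x,R)$ is small. Let $A$ be either a closed ball of radius $s\leq 1/2$, or $M$, in which case put $s=1/2$. Set $t=10^{-4(d+3)}s$, and choose a $t$-dense set of points $p_i\in A$ of bounded cardinality. Put $\rho_j=2\cdot10^{4j}t$ and $U_i^j=B(p_i,\rho_j)$. If $i\in J$ and $U^j_J\neq\emptyset$, then
$$
U_J^j\subset B(p_i,\rho_j)\subset B(p_i,1000\rho_j)\subset U_J^{j+1}\ .
$$
Call the pairs $(p_i,1000\rho_j)$, $0\leq j\leq d$, the children of $A$. If they are all good, then the inclusion of $A$ in its $s$-neighbourhood is small by Lemma~\ref{l:cover}.

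We build a tree, starting from the children of $M$. Apply Lemma~\ref{l:step} to each pair $(x,R)$ that occurs. In the first alternative the pair is good, and we make it a leaf. In the second, we attach to it the children of $\bar B(x',s)$. If these are good, then so is $(x,R)$.

A child $(p,R')$ of $(x,R)$ has an $(R,s/2)$-blocked centre, and satisfies $d(x,p)\leq R$ and $R'\leq s/200$. So Lemma~\ref{l:chain} applies to the centres along any branch, and the depth of the tree is bounded. Moreover, $R/R'$ is at most a bounded multiple of $1/\varepsilon$. Hence the inverses of all radii and Lebesgue numbers in the tree are of polynomial size, as Lemma~\ref{l:cover} requires. Induction from the leaves, in a bounded number of steps, completes the proof.
\end{proof}

We shall use some elementary linear algebra. An integer matrix of bounded dimensions is brought to echelon form by a bounded number of B\'ezout operations on pairs of columns. If its entries are of polynomial size, then so are those of the transformation and its inverse. It follows that kernels, images, saturations, and complements of saturated sublattices have bases of polynomial size.

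\begin{lem}\label{l:LA}
Let $\Theta\colon E\to E'$ be a map of complexes of based free abelian groups of bounded ranks. Assume that $\Theta$ and the differentials have entries of polynomial size. Then $|\Tors H(E)|$ is of polynomial size. The image of $H(\Theta)$ has a generating set of bounded cardinality, and a basis modulo torsion, coming from cycles in $E$ with coordinates of polynomial size.
\end{lem}
\begin{proof}
The order of the torsion in each degree divides a non-zero minor of a differential. For generators, take a basis of the lattice of cycles. For the basis modulo torsion, take a complement to the saturated sublattice of cycles whose images are rational boundaries.
\end{proof}

By Proposition~\ref{p:small}, the identity is homotopic to a thin map $\sum a_i(\cdot)e_i$. Let $F$ be the subcomplex, in degrees $\leq d$, generated by the $e_i$ and their boundaries. With $\iota$ its inclusion, we have in these degrees
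\begin{equation}\label{eq:dom}
g\colon C_*(M)\to F\ ,\qquad \id-\iota g=\partial h+h\partial\ ,
\end{equation}
where $g$ is a chain map and $h$ is controlled. Elements of $F$ are determined by the coefficients of boundedly many simplices. So $F$ has a basis of chains of polynomial size in which $\partial$ has entries of polynomial size and the coordinates of $g$ are controlled.

\begin{prop}\label{p:hom}
The order of $\Tors H_*(M;\Z)$ is of polynomial size. Modulo torsion, $H_*(M;\Z)$ has a basis of boundedly many cycles of polynomial size, and $H^*(M;\Z)$ has a basis of controlled cocycles. In this basis the coordinates of any controlled cocycle are of polynomial size.
\end{prop}
\begin{proof}
In degrees $\leq n$, formula~\eqref{eq:dom} identifies the homology and cohomology of $M$ with the images of the maps induced by $g\iota\colon F\to F$. Apply Lemma~\ref{l:LA}. For the last claim, evaluate on the homology basis and use Cramer's rule.
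\end{proof}

\section{Pontryagin classes}

We have no upper curvature bound, so we estimate the Pontryagin classes through signatures instead of curvature forms. Let $L(M)$ be the total Hirzebruch class.

\begin{prop}\label{p:L}
If $M$ is oriented and $z$ is a controlled cocycle, then $\langle L(M)\cup z,[M]\rangle$ is of polynomial size.
\end{prop}
\begin{proof}
Let $z$ have degree $k$, with $n-k=4j$. We may assume that $k=2l+1$ is odd. Otherwise we replace $M$ by $M\times S^1$, and $z$ by its cross product with a controlled generator of $H^1(S^1)$.

We first realize a multiple of $z$ by a map to $S^k$, using a rounding argument as in~\cite{CDMW}. Apply Lemma~\ref{l:nerve} with $\eta=1$. The values of the simplicial cocycle $\psi^*z$, and hence the norm of its Whitney form, are of polynomial size. Take an edgewise subdivision $K'$ of $K$, of order of polynomial size, such that the integrals of this form over $k$-simplices define a real cocycle $\omega$ with values in $[-1,1]$. Write $\omega=z'+\delta b$ with $z'$ integral. Then $z'+\delta\lfloor b\rfloor$ is an integral cocycle with values in $[-k-2,k+2]$.

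This cocycle defines a simplicial map from $K'$ to the standard simplicial model of $K(\Z,k)$. The image lies in a finite subcomplex $Y$ depending only on $k$ and the bound on $\dim K$. Since $k$ is odd, Serre's finiteness theorem gives a map $Y\to S^k$ which pulls back the generator $u$ to a positive multiple of the tautological class. Fix such a map, Lipschitz on each simplex. By composing and smoothing we obtain $f\colon M\to S^k$, with Lipschitz constant of polynomial size, such that $f^*u$ is rationally a positive integer multiple of $[z]$.

Next we use Gromov's device~\cite[Section 4]{G2}. Let $\Sigma$ be a closed hyperbolic surface and $B=\Sigma^l$. As $\Sigma\times\R$ embeds in $\R^3$, we can fix an embedding of $B\times\R$ in $S^k$. We may assume that $f$ is transverse to $B\times\{-1,0,1\}$. Put
$$
V=f^{-1}(B\times 0)\ ,\quad W_-=f^{-1}(B\times[-1,0])\ ,\quad W_+=f^{-1}(B\times[0,1])\ ,\quad W=W_-\cup W_+\ .
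$$
A flat bundle $\mathcal X$ with a non-degenerate Hermitian form splits topologically into positive and negative parts $\mathcal X_\pm$. Lusztig's theorem~\cite{L} computes the signature of the middle cohomology of a closed oriented even-dimensional manifold with coefficients in $\mathcal X$. It is the evaluation of $L\cdot\mathrm{ch}(\mathcal X_+-\mathcal X_-)$ on the fundamental class, up to a universal sign and power of $2$ in each summand.

Uniformization gives a flat $SU(1,1)$-bundle on $\Sigma$ for which $\mathrm{ch}(\mathcal X_+-\mathcal X_-)$ is, up to sign, the Euler class. Let $\mathcal X$ be its $l$-fold external tensor power on $B$, pulled back to $W$. Then
$$
\operatorname{sign}(V;\mathcal X)=c\,\langle L_j(M)\cup f^*u,[M]\rangle\ ,
$$
with $c\neq 0$ depending only on $j$ and $l$.

Let $H$ be the middle cohomology of $V$ with coefficients in $\mathcal X$, and let $(p,q)$ be the type of its form. Let $A_\pm\subset H$ be the images of the cohomology of $W_\pm$. By duality, the image of the middle cohomology of $W_\pm$ in that of its boundary is its own annihilator. Extending a class in $A_\pm^\perp$ by zero on the rest of this boundary, we see that $A_\pm^\perp\subset A_\pm$. Thus $A_\pm^\perp$ is isotropic, and
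$$
\dim(A_+\cap A_-)\geq p+q-2\min(p,q)=|\operatorname{sign}(V;\mathcal X)|\ .
$$
By the Mayer--Vietoris sequence, $A_+\cap A_-$ is the image of the cohomology of $W$.

Finally, the inverse of the distance from $V$ to $M\setminus W$ is of polynomial size. Apply Lemma~\ref{l:nerve} again, with $\eta$ at most a third of this distance. Up to homotopy, the inclusion $V\to W$ then factors through the union of the simplices meeting $\varphi(V)$. Hence $\dim(A_+\cap A_-)$ is at most $2^l$ times the number of simplices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:inv}]
Proposition~\ref{p:hom} bounds the torsion and provides the basis. Cup products of controlled cocycles are controlled, so the structure constants are of polynomial size. The Poincar\'e pairing is unimodular and of bounded rank, so its inverse matrix also has entries of polynomial size. By Proposition~\ref{p:L}, the same holds for the coordinates of the classes $L_j(M)$. The rational Pontryagin classes and their products are universal polynomials in these classes.
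\end{proof}

\section{Counting simply connected manifolds}

We now encode homotopy types by boundedly many integers. For $k\geq 2$ let $K(k)$ be the simplicial group whose $m$-simplices are the normalized integral $k$-cocycles on $\Delta^m$. It is a model of $K(\Z,k)$. Let $E(k)$ be the analogous group of cochains. The coboundary $E(k)\to K(k+1)$ is onto, with kernel $K(k)$. We fix a linear splitting and bases in each degree.

A normalized $(k+1)$-cocycle $c$ on a simplicial set $P$ is a map $P\to K(k+1)$. Let $P[c]$ be the pullback of $E(k)$. Then $P[c]_m=P_m\times K(k)_m$, and every simplicial operator $\theta$ acts by
\begin{equation}\label{eq:twist}
\theta(p,u)=(\theta p,\theta u+\tau_\theta(p))\ ,
\end{equation}
where $\tau_\theta(p)$ is a fixed linear function of the values of $c$ on the faces of $p$. A lift of $f\colon X\to P$ to $P[c]$ is the same as a normalized cochain $b$ with $\delta b=f^*c$.

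A \emph{tower} is obtained from a point by finitely many such steps, where each $c$ is required to be an integer-valued polynomial on the lattice $P_{k+1}$. We give the new coordinates $u$ the weight $w=\max(1,\deg c)$, where degrees are computed using the earlier weights. Let $\Pol_e(P)$ consist of the integer-valued polynomial cochains of weighted degree at most $e$. By~\eqref{eq:twist} this is a cosimplicial subgroup of the cochains $C^*(P)$. In each degree it has a finite basis of products of binomial coefficients.

The \emph{shape} of a tower is the list of the pairs $(k,w)$. Its \emph{height} is the largest absolute value of the coefficients of its defining cocycles. There are at most $(2H+1)^C$ towers of a given shape and height at most $H$, with $C$ depending only on the shape. Likewise, for fixed shape, $e$ and cochain degree, the matrix entries of $\delta$ on $\Pol_e(P)$ are bounded by a polynomial in $H$.

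Ekedahl~\cite{E} proved that the inclusion of the integer-valued polynomial cochains on $K(k)$ into all integral cochains is an isomorphism on cohomology. We need a version for towers which is uniform in the height.

\begin{lem}\label{l:E}
Given a shape and integers $m$ and $e$, there is an $e'\geq e$ with the following property. If $P$ has this shape and $c$ is a cochain of degree at most $m$ with $\delta c\in\Pol_e(P)$, then $c$ is the sum of a coboundary and an element of $\Pol_{e'}(P)$.
\end{lem}
\begin{proof}
The claim is that $C^*(P)/\Pol_e(P)\to C^*(P)/\Pol_{e'}(P)$ is zero on cohomology in degrees $\leq m$. It is trivial for a point. We assume it for $P$ and prove it for a one-step extension $P'$ with fiber $K=K(k)$.

Let $\Pol_a(K)$ denote the polynomial cochains of ordinary degree at most $a$, and put $Q_a=C^*(K)/\Pol_a(K)$. The groups $H^j(Q_a)$ are finitely generated, and their direct limit over $a$ vanishes by Ekedahl's theorem. So for each $a$ there is an $a'$ such that $Q_a\to Q_{a'}$ is zero on cohomology in degrees $\leq m$.

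Let $C_a\subset C^*(P')$ be the subcomplex of cochains which, for each fixed $p$, are polynomials of degree at most $a$ in $u$. Filter $C^*(P')/C_a$ by the skeleta of $P$. Over each simplex of $P$ the fibration is trivialized by translations in $u$, and these preserve degrees. By the Eilenberg--Zilber theorem, the term $E_1^{i,j}$ of the spectral sequence is therefore a product of copies of $H^j(Q_a)$, one for each non-degenerate $i$-simplex. Thus passing from $a$ to $a'$ raises the filtration of every cohomology class of degree $\leq m$, and doing so $m+1$ times kills the class. Since $\Pol_e(P')\subset C_e$, we can change $c$ by a coboundary so that $c\in C_a$, with $a$ depending only on $k$, $m$ and $e$.

We now lower $a$. Translations act trivially on $G=\Pol_a(K)/\Pol_{a-1}(K)$, which is free of finite rank in each degree. Hence $C_a/C_{a-1}$ is the untwisted cosimplicial tensor product $C^*(P)\otimes G$. The image of $c$ is a cocycle in $(C^*(P)/\Pol_e(P))\otimes G$. By the Eilenberg--Zilber theorem we may replace this by the tensor product of complexes. Filtering that by the degree in $G$, we get graded pieces which are finite sums of shifted copies of $C^*(P)/\Pol_e(P)$. Applying the induction hypothesis $m+1$ times, we see that our cocycle bounds once $e$ is increased to a suitable $e_1$.

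It follows that $c=\delta b+c_1+c_2$, with $c_1\in\Pol_{e_1+aw}(P')$ and $c_2\in C_{a-1}$. As $\delta c_2\in\Pol_{e_1+aw}(P')$, we can repeat the argument for $c_2$. It ends at $C_{-1}=0$.
\end{proof}

Let $X$ be the simplicial set of Lipschitz simplices in $M$, which is weakly equivalent to $M$. A map from $X$ to a tower is \emph{controlled} if all its coordinates are controlled cochains. A tower is \emph{admissible} if its height is of polynomial size and its shape lies in a finite set depending only on $n$ and $D$. For $f\colon X\to P$, the relative cohomology $H^*(P,X)$ is that of the complex
$$
\mathcal D^m=C^m(P)\oplus C^{m-1}(X)\ ,\qquad\delta(c,b)=(\delta c,f^*c-\delta b)\ .
$$

\begin{lem}\label{l:rel}
Let $f\colon X\to P$ be a controlled map to an admissible tower, and let $m\leq n+2$. Then $H^m(P,X)$ has a generating set of bounded cardinality, and a basis modulo torsion, represented by normalized cocycles $(c,b)$ of the following kind: $b$ is controlled, and $c$ is a polynomial of bounded degree with coefficients of polynomial size.
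\end{lem}
\begin{proof}
Let $\mathcal D_e\subset\mathcal D$ be the subcomplex where $c\in\Pol_e(P)$. Let $\mathcal E_e=\Pol_e(P)\oplus F^{*-1}$ be the analogous complex for the map $\iota^*f^*$, where $F^*$ is the dual of the complex in~\eqref{eq:dom}. In the degrees we need, the formulae
$$
R(c,b)=(c,\iota^*b)\ ,\qquad S(c,\beta)=(c,g^*\beta+h^*f^*c)
$$
define chain maps $R\colon\mathcal D_e\to\mathcal E_e$ and $S\colon\mathcal E_e\to\mathcal D_e$. For a cocycle we have $SR(c,b)=(c,b-\delta h^*b)$, so $SR$ is the identity on cohomology.

By Lemma~\ref{l:E}, applied to cocycles on $P$, there is a bounded $e$ for which $H^m(\mathcal D_e)\to H^m(\mathcal D)$ is onto. Applying it again, we find a bounded $e'$ such that a cocycle in $\mathcal D_e^m$ which bounds in $\mathcal D$ already bounds in $\mathcal D_{e'}$. Thus $S$ maps $H^m(\mathcal E_e)$ onto $H^m(P,X)$, with the same kernel as $RS\colon H^m(\mathcal E_e)\to H^m(\mathcal E_{e'})$.

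Lemma~\ref{l:LA} applies to this last map. The images under $S$ of the cocycles it provides have the required bounds. The natural projection to normalized cochains preserves these bounds.
\end{proof}

\begin{prop}\label{p:tower}
If $M$ is simply connected, then there is a controlled $(n+1)$-connected map from $X$ to an admissible tower.
\end{prop}
\begin{proof}
The map to a point is $2$-connected. Suppose we have a controlled $k$-connected map to an admissible tower $P$, with $2\leq k\leq n$. We improve it in two steps.

First take generators $(c_i,b_i)$, $i=1,\ldots,r$, of $H^{k+2}(P,X)$ as in Lemma~\ref{l:rel}. The $c_i$ define an admissible tower $P'\to P$ with fiber $K(\Z^r,k+1)$. The $b_i$ define a controlled lift of $X$, which is again $k$-connected. Since $P$ is simply connected and the fiber has no integral cohomology in degree $k+2$, the Serre spectral sequence gives $H^{k+2}(P,P')=\Z^r$ and $H^{k+3}(P,P')=0$. The basis of $\Z^r$ maps to our generators of $H^{k+2}(P,X)$. So the exact sequence of the triple shows that $H^{k+2}(P',X)=0$. By the universal coefficient and Hurewicz theorems, $\pi_{k+1}(P',X)=H_{k+1}(P',X)$ is free.

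Now extend $P'$ in the same way, using a basis of $H^{k+1}(P',X)$ from Lemma~\ref{l:rel}. This is the usual Moore--Postnikov step which kills $\pi_{k+1}(P',X)$. The new lift is therefore $(k+1)$-connected. Since the number of steps is bounded, all towers remain admissible and all maps remain controlled.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Orient $M$, and choose $f\colon X\to P$ by Proposition~\ref{p:tower}. The number of possible towers is of polynomial size. For each of them fix boundedly many cocycles $z_i$ which generate its cohomology in degrees $\leq n$. By Lemmas~\ref{l:E} and~\ref{l:LA} we can take these to be polynomials of bounded degree with coefficients of polynomial size. The rational numbers $\langle L(M)\cup f^*z_i,[M]\rangle$ have bounded denominators, and they are of polynomial size by Proposition~\ref{p:L}. So the number of possibilities for $P$ together with these numbers is of polynomial size.

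Suppose that $M$ and $M'$ have the same data. As both maps to $P$ are $(n+1)$-connected, there is a map $M'\to M$ which commutes with them up to homotopy. It is an isomorphism on homology, hence a homotopy equivalence. The numbers for the $z_i$ of degree $n$ show that it preserves orientations. By Poincar\'e duality, the others show that it preserves the $L$-classes, and so the rational Pontryagin classes.

It remains to count such $M'$ for fixed $M$. We use the surgery exact sequence~\cite{B}
$$
L_{n+1}(\Z)\longrightarrow\mathcal S(M)\longrightarrow[M,G/O]\ .
$$
The first group acts through the finite group $bP_{n+1}$, so the fibers of the second map have bounded cardinality. Give $[M,G/O]$ the group structure defined by Whitney sum. Since $G/O\to BSO$ is a rational equivalence, the normal invariant of $M'\to M$ is a torsion element.

The groups $\pi_i(G/O)$ are finitely generated, and the differentials of the Atiyah--Hirzebruch spectral sequence have torsion images. Therefore
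$$
|\Tors[M,G/O]|\leq\prod_{i\leq n}|\Tors H^i(M;\pi_i(G/O))|\ .
$$
By Proposition~\ref{p:hom}, the right-hand side is of polynomial size.
\end{proof}

\section{Examples with polynomial growth}

For the lower bound in Corollary~\ref{c} we follow the cobordism argument of~\cite{K}. In place of the bundles over $S^4$ used there and by Dessai and Tuschmann~\cite{DT}, we take torus quotients, whose volumes are easy to estimate.

For $j,k\geq 1$, let $Y_{j,k}$ be the quotient of $S^3\times S^3\times S^{4j+1}$ by the free isometric action of $T^3$ given by
$$
(s_1,s_2,t)\cdot(p_1,p_2,q)=(s_1p_1,\ s_2p_2,\ ts_1s_2^kq_0,\ tq_1,\ldots,tq_{2j})\ .
$$
It is a simply connected $\C P^{2j}$-bundle over $S^2\times S^2$. The quotient metric has nonnegative sectional curvature and diameter at most $\sqrt3\pi$. The orbits have volume $O(k)$, so $\vol Y_{j,k}\geq c_j/k$.

\begin{lem}\label{l:Y}
The rational cobordism classes satisfy $[Y_{j,k}]=k[Y_{j,1}]$. The signature of $Y_{j,k}$ is zero, and its Thom number $s_{j+1}$ is $2kj(2j+3)$.
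\end{lem}
\begin{proof}
Let $x_1$ and $x_2$ be the generators of the cohomology of the base, and put $a=x_1+kx_2$. The fiberwise hyperplane class $y$ satisfies $y^{2j}(y+a)=0$. We have $a^3=0$, and $a^2y^{2j}$ evaluates to $2k$. The total Pontryagin class is $(1+y^2)^{2j}(1+(y+a)^2)$. Hence every Pontryagin number is a fixed multiple of $k$. This includes the signature, which must vanish because the Betti numbers do not depend on $k$. Finally, $s_{j+1}$ is the evaluation of
\[
2j\,y^{2j+2}+(y+a)^{2j+2}=\big(2j+1-(2j+2)+(j+1)(2j+1)\big)a^2y^{2j}=j(2j+3)\,a^2y^{2j}\ .\qedhere
\]
\end{proof}

In particular, for fixed $j$ the manifolds $Y_{j,k}$ are pairwise non-diffeomorphic. This gives the lower bound $c/v$ on the number of diffeomorphism types mentioned in the introduction.

\begin{proof}[Proof of Corollary~\ref{c}]
The upper bound is part of Theorem~\ref{t:inv}. By Lemma~\ref{l:Y} and Thom's criterion~\cite{T}, the classes of $\C P^2$ and of the $Y_{j,1}$ are polynomial generators of $\Omega_*\otimes\Q$. The signature vanishes on all monomials of dimension $4m$ except $(\C P^2)^m$. So $f$ is non-zero on some monomial with $l\geq 1$ factors of the form $Y_{j,1}$.

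Replace each of these factors by $Y_{j,k}$. This multiplies $f$ by $k^l$. After rescaling by a factor independent of $k$, the product has diameter at most $1$ and volume at least $ck^{-l}$. Taking the largest $k$ with $ck^{-l}\geq v$ gives the lower bound.
\end{proof}

\end{document}
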